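# Mean-field spanning trees on vertex-transitive graphs: a sharp criterion, and the diameter in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which bounded-degree vertex-transitive graphs have mean-field uniform spanning trees. The criterion is $D^4=o\big(N\sum_{r\le D}r^3/v(r)\big)$, where $N$ is the number of vertices, $D$ the diameter and $v(r)$ the volume of a ball. Under this condition the tree converges to the Brownian continuum random tree in the Gromov–Hausdorff–Prokhorov sense. This settles the problem of Archer, Nachmias and Shalev for $\mathbb Z_n^4$, and gives the limit law of the diameter of its uniform spanning tree.

## 1. Introduction

Let $G=G_n=(V,E)$ be finite connected loopless vertex-transitive graphs with $N=|V|\to\infty$. We usually suppress $n$. Let $\pi$ be the uniform measure on $V$, and let $\mathcal T$ be the uniform spanning tree, with graph metric $d_{\mathcal T}$. Let $x_1,x_2,\dots$ be independent samples from $\pi$, independent of $\mathcal T$. Write $\mu_k$ for the law of the distance matrix of $k$ random points of the Brownian continuum random tree (CRT).

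### Previous results

- Aldous [A] proved convergence to the CRT on complete graphs.
- Peres and Revelle [PR] proved convergence of distance matrices under two assumptions. The return probabilities satisfy $\sum_{t\le\sqrt N}(t+1)p_t=O(1)$, and the uniform mixing time is $O(N^{1/2-\delta})$ for some $\delta>0$. This covers $\mathbb Z_n^d$ for $d\ge5$.
- In that setting, Michaeli, Nachmias and Shalev [MNS] proved that $\mathcal T$ has diameter of order $\sqrt N$. Archer, Nachmias and Shalev [ANS] then proved Gromov–Hausdorff–Prokhorov (GHP) convergence.
- Both assumptions fail on $\mathbb Z_n^4$. There Schweinsberg [S] proved convergence of distance matrices on the scale $\gamma_nn^2(\log n)^{1/6}$, with $\gamma_n\asymp1$.

Distance matrices do not detect long branches of small mass, so they give no upper bound on the diameter. GHP convergence on $\mathbb Z_n^4$ is posed as an open problem in [ANS].

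On the infinite lattice $\mathbb Z^4$, Hutchcroft and Sousi [HS] found the logarithmic corrections, and Liu [Li] recently obtained a local Gromov-weak limit, leaving GHP tightness open. For all transitive graphs, Cai [C] proved the lower bound $\mathbb E\,d_{\mathcal T}(x_1,x_2)\ge\sqrt N-1$.

### New results

Let $P$ be the kernel of the lazy random walk. Let $0=\lambda_0<\lambda_1\le\dots\le\lambda_{N-1}\le1$ be the eigenvalues of $I-P$, and put
$$Q=\sum_{j\ge1}\lambda_j^{-2},\qquad T=\sqrt Q,\qquad B=Q/N .$$
By [PSSS], $T$ is the order of the time needed for the ranges of two walks to meet.

Call $(G_n)$ **mean-field** if the CRT law holds for typical fixed tuples of vertices. That is, there are $\ell_n>0$ such that, for every $k$ and every bounded continuous $f$,
$$\mathbb E\Big[f\big((d_{\mathcal T}(x_i,x_j)/\ell_n)_{i,j\le k}\big)\,\Big|\,x_1,\dots,x_k\Big]\longrightarrow\mu_k(f)\quad\text{in probability.}$$
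This determines $\ell_n$ up to a factor $1+o(1)$.

**Theorem A.** Suppose the degrees are bounded. Let $D$ be the diameter of $G$ and $v(r)$ the number of vertices in a ball of radius $r$. The following are equivalent.

- (a) $D^4=o\big(N\sum_{r=1}^Dr^3/v(r)\big)$.
- (b) $\lambda_1^2Q\to\infty$.
- (c) $(G_n)$ is mean-field.

When they hold, $(\mathcal T,d_{\mathcal T}/\ell_n,\pi)$ converges in law to the CRT in the GHP topology.

The next theorem allows arbitrary degrees. It also allows edge conductances that are invariant under a transitive group of automorphisms.

**Theorem B.** (i) Suppose that
$$\text{(S1)}\quad\lambda_1^2Q\to\infty,\qquad\qquad\text{(S2)}\quad\sum_{j\ge1:\ \lambda_j\le B^4/T}\lambda_j^{-2}=o(Q).$$
Then $(G_n)$ is mean-field and GHP convergence to the CRT holds.

(ii) Every mean-field sequence satisfies (S1).

If $B$ is bounded, as it is under the assumptions of [PR, ANS], both hypotheses reduce to $1/\lambda_1=o(\sqrt N)$.

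On $\mathbb Z_n^3\times\mathbb Z_h$ with $3\le h\le n$, we have $\sum r^3/v(r)\asymp\log h+n/h$ and $D^4/N\asymp n/h$. So Theorem A, with the scale identified in [S], gives the following.

**Corollary C.** On $\mathbb Z_n^4$, the uniform spanning tree rescaled by $\gamma_nn^2(\log n)^{1/6}$ converges to the CRT in the GHP topology. In particular,
$$\frac{\operatorname{diam}\mathcal T}{\gamma_nn^2(\log n)^{1/6}}\ \xrightarrow{\ d\ }\ \operatorname{diam}(\mathrm{CRT}).$$
The tori $\mathbb Z_n^3\times\mathbb Z_h$, $3\le h\le n$, are mean-field if and only if $h\log n/n\to\infty$.

Theorem A is a spanning-tree counterpart of the cover-time criterion of Berestycki, Hermon and Teyssier [BHT]. Its necessity statement concerns property (c). We do not claim that (a) is necessary for convergence of the unlabelled tree alone.

### Method

We use the key idea of [S], which builds on [PR]: a long block of a random walk acts as a single step of a walk on a complete graph. Three further arguments replace the lattice estimates of [S] and give tightness.

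1. On any transitive graph, a bound on the mean length of loop-erased walk implies bounds on all moments (Section 3).
2. Exchangeability forces the subtree spanned by many random vertices to be hit quickly (Section 4).
3. Erasing each block backwards removes the need for cut points (Section 5).

## 2. Preliminaries

For a finite path $\omega$, let $|\omega|$ be its number of steps and $\mathrm{LE}(\omega)$ its chronological loop-erasure. Let $\mathrm{BE}(\omega)$ be obtained by reversing $\omega$, loop-erasing, and reversing again. Concatenation is written $\oplus$. Constants $c,C$ do not depend on $n$.

We use Wilson's algorithm [W] and the following known results.

**(I1)** Run Wilson's algorithm with walks that are killed with a fixed probability before each step, each killed walk starting a new tree. The law of the resulting spanning forest does not depend on the order of the starting vertices. The forest can be coupled to be a subgraph of $\mathcal T$ (a consequence of the Feder–Mihail theorem; see [PR, §7]).

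**(I2)** [LPS, Lemma 1.2] If $X,Y$ are independent transient or killed Markov chains with the same kernel, then $\mathbb P(\mathrm{LE}(X)\cap Y\ne\emptyset)\ge2^{-8}\,\mathbb P(X\cap Y\neq\emptyset)$.

**(I3)** [A] In the uniform spanning tree of $K_m$, the distance matrix of $k$ uniform vertices, divided by $\sqrt m$, converges to $\mu_k$. The mean distance is $O(\sqrt m)$. The CRT is compact, its measure has full support, and $k$ samples are the leaves of a binary tree with positive edge lengths.

**(I4)** [Bu] If $Z_1,\dots,Z_k\ge0$ are adapted, with conditional means at most $a_1$ and conditional $L^q$ norms at most $a_q$, then $\|\sum Z_i\|_q\le R_q(ka_1+k^{1/q}a_q)$. Here $R_q$ depends only on $q$.

**(I5)** [AGG] Let $(I_{bb'})_{b<b'\le\nu}$ be indicators of mean $\chi$, each independent of the family of those sharing no index with it. Suppose that the product of any two distinct ones has mean at most $\chi'$. Then the array is within total variation distance $C\nu^3(\chi^2+\chi')$ of an i.i.d. Bernoulli$(\chi)$ array.

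**(I6)** [ALW; ANS, §6] Convergence of all distance matrices to those of the CRT implies GHP convergence if, for every $\varepsilon>0$, the reciprocal of the smallest mass of an $\varepsilon$-ball is tight.

### Random walk estimates

Fix $o\in V$ and put
$$p_t=P^t(o,o),\qquad\varepsilon_t=Np_t-1,\qquad g_t=\sum_{i<t}P^i,\qquad B_t=\sum_yg_t(o,y)^2.$$
Since $P$ is symmetric, positive semidefinite and transitive, $p_t$ is nonincreasing and $|NP^t(x,y)-1|\le\varepsilon_t$. With $\psi(y)=y^2e^{-y}\le1$,
$$t^2\varepsilon_t\le\sum_{j\ge1}\frac{\psi(\lambda_jt)}{\lambda_j^2},\qquad NB_t=t^2+\sum_{j\ge1}\frac{(1-(1-\lambda_j)^t)^2}{\lambda_j^2}.\tag{1}$$
Note that $T\ge\sqrt{N-1}$. By (1),
$$Np_t\le2Q/t^2,\qquad NB_t\le2Q\qquad(1\le t\le T).\tag{2}$$

The next lemma follows arguments of Lawler [La] and [PSSS].

**Lemma 1.** Let $X,Y$ be independent walks.

(i) Suppose they have the same initial law, and let $J=\#\{(i,j):i,j<t,\ X_i=Y_j\}$. Then $\mathbb EJ^2\le4B_t\,\mathbb EJ$, and so $\mathbb P(J>0)\ge\mathbb EJ/(4B_t)$. This remains true if both walks are killed on hitting a given set.

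(ii) Let $I,I'$ be integer intervals with at least $t$ elements each. If $X$ or $Y$ is stationary, then
$$\mathbb P(X[I]\cap Y[I']\ne\emptyset)\le128|I||I'|/(NB_t).$$
If $I$ and $I'$ are at distance at least $t$, then
$$\mathbb P(X[I]\cap X[I']\ne\emptyset)\le128|I||I'|\,p_t/B_t.$$

*Proof.* (i) Let $U_z$ count the visits of $X$ to $z$ before time $t$, and let $a(z)=\mathbb EU_z$. Then $\mathbb EU_zU_{z'}\le(a(z)+a(z'))g_t(z,z')$. Hence
$$\mathbb EJ^2=\sum_{z,z'}(\mathbb EU_zU_{z'})^2\le4B_t\sum_za(z)^2=4B_t\,\mathbb EJ.$$

(ii) Call a time $j$ *good* if $\sum_{l<t}g_t(Y_j,Y_{j+l})\ge B_t/2$. Given $Y[0,j]$, this sum is distributed as $\mathbb E[J\mid Y]$ for two walks started at $o$. It has mean $B_t$ and second moment at most $4B_t^2$. By Paley–Zygmund, $j$ is good with conditional probability at least $1/16$.

Condition on $X$ and apply this at the first $j\in I'$ with $Y_j\in X[I]$. The intersection probability is then at most $16$ times the probability that $X_i=Y_j$ for some $i\in I$ and some good $j\in I'$.

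Now condition on $Y$ and stop $X$ at the first such $i$. The expected number of intersections in $[i,i+t)\times[j,j+t)$ is at least $B_t/2$. Therefore
$$\mathbb P(X[I]\cap Y[I']\neq\emptyset)\le\frac{32}{B_t}\sum_{i\in I+[0,t)}\ \sum_{j\in I'+[0,t)}\mathbb P(X_i=Y_j).$$
In the stationary case each summand is $1/N$.

For the last claim we may take $X$ stationary and two-sided, with $I$ before $I'$. Apply the display to the past and future of $X$ from time $\max I$, given the position at that time. Each summand is then $p_{i+j}\le p_t$. ∎

## 3. Moments of the loop-erased length

Sections 3 and 4 hold on every transitive graph, with universal constants.

Let $\eta$ be a simple path and $X$ a walk started at its last vertex. Put
$$S_t=\mathrm{LE}(\eta\oplus X[0,t]),\qquad H_t=|S_t|,$$
$$Z(s,u)=H_u-\min_{[s,u]}H,\qquad W(s,u)=\max_{s\le v\le u}Z(s,v).$$
Thus $Z(s,u)$ is the length of the part of $S_u$ created after time $s$. Both $Z$ and $W$ are subadditive over adjacent intervals. Given $X[0,s]$, the process $Z(s,s+\cdot)$ has the law of $Z(0,\cdot)$ for the initial path $S_s$.

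When $\eta$ is a single vertex, $H_t=Z(0,t)$, and we write $h(t)=\mathbb EH_t$. Define
$$K=\max_{1\le t\le T}h(t)\,t^{-2/3}\ge\tfrac12,\qquad L=KT^{2/3}.$$

Let $a$ be the first vertex along $\eta$ that lies in $X[0,t]$. Let $\eta^a$ be the initial segment of $\eta$ ending at $a$, and let $\sigma\le t$ be the last time $X$ visits $a$. Then $S_t=\eta^a\oplus\mathrm{LE}(X[\sigma,t])$. The next lemma is a form of Lawler's reversibility of loop-erasure [La, §7.2].

**Lemma 2.** Let $A\subset V$ be disjoint from $\eta$. On the event $X[0,t]\cap A=\emptyset$, the pair $(a,\mathrm{BE}(X[\sigma,t]))$ has the same law as $(a,\mathrm{LE}(X[\sigma,t]))$.

*Proof.* The case $\sigma=t$ is trivial. Otherwise condition on $a$, $\sigma$, $X[0,\sigma+1]$ and $X_t$. Then $X[\sigma+1,t]$ is a walk of given duration and endpoints, conditioned to stay in $U=V\setminus(\eta^a\cup A)$.

Write $P(\omega)$ for the product of transition probabilities along $\omega$, and $P_U$ for the restriction of $P$ to $U$. For a simple path $\gamma\subset U$, the last-exit decomposition and Cramer's rule give
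$$\sum_{\omega\subset U:\ \mathrm{LE}(\omega)=\gamma}z^{|\omega|}P(\omega)=z^{|\gamma|}P(\gamma)\,\frac{\det(I-zP_{U\setminus\gamma})}{\det(I-zP_U)}.$$
The right side is unchanged when $\gamma$ is reversed. So the same formula holds with BE in place of LE. Compare coefficients of $z$. ∎

**Proposition 3.** For every $q\ge1$ and every $\eta$,
$$\|W(0,t)\|_q\le C_qKt^{2/3}\quad(t\le T),\qquad\|W(0,t)\|_q\le C_qL(1+t/T)\quad(t\geq0).$$

*Proof.* We may assume $q\ge3$. Put $z_q(t)=\max_\eta\|Z(0,t)\|_q$, and define $z_1$ likewise. Let $\Lambda<\infty$ be the maximum of $z_q(t)t^{-2/3}$ over powers of two $t\le T$.

Fix such a $t$. For $k\ge0$ let $\Xi_k$ be the sum, over $k<i\le\log_2t$, of the maximum of $Z$ over the $2^i$ dyadic subintervals of $[0,t]$ of length $t2^{-i}$. Then
$$\|\Xi_k\|_q\le\sum_{i>k}2^{i/q}\Lambda(t2^{-i})^{2/3}\le4\cdot2^{-k/3}\Lambda t^{2/3}.$$
Binary expansion and subadditivity give
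$$W(0,t)\le\max_vZ(0,v)+\Xi_k,\tag{3}$$
where $v$ ranges over the at most $2^k$ multiples of $\max(1,t2^{-k})$ in $(0,t]$.

By Lemma 2, for any $\eta$ the variable $Z(0,t)$ has the law of $|\mathrm{BE}(X[\sigma,t])|$. This is at most $\max_{s\le t}|\mathrm{BE}(X[s,t])|$. By transitivity and time reversal, that maximum has the law of $W(0,t)$ for a one-vertex initial path. Applying (3) to a one-vertex path gives
$$z_1(t)\le(2^kK+4\cdot2^{-k/3}\Lambda)\,t^{2/3}.$$

If $t\ge2^l$, split $[0,t]$ into $2^l$ equal intervals and apply (I4):
$$z_q(t)t^{-2/3}\le R_q\Big[2^{l/3}\big(2^kK+4\cdot2^{-k/3}\Lambda\big)+2^{-l/3}\Lambda\Big].$$
Choose $l$, and then $k$, depending only on $q$, so that the coefficient of $\Lambda$ is at most $1/2$. For $t<2^l$ use $z_q(t)\le t$ and $K\ge1/2$. We obtain $\Lambda\le C_qK+\Lambda/2$, so $\Lambda\le2C_qK$.

Now (3) with $k=0$ proves the first bound for powers of two. Subadditivity of $W$ gives the rest. ∎

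## 4. Every vertex is close to the sampled subtree

Let $A_M$ be the subtree of $\mathcal T$ spanned by $x_1,\dots,x_M$. For $A\subset V$, let $\tau_A$ be its hitting time and $\theta(A)$ the top eigenvalue of $P_{V\setminus A}$, with $\theta(V)=0$. Then $\mathbb P_\pi(\tau_A>s)\le\theta(A)^s$.

**Lemma 4.** For $M\ge2$ and $1\le t\le T$,
$$\mathbb P\big(\theta(A_M)^t\ge\tfrac12\big)\le C(T/t)^4/M.$$

*Proof.* For $i\le M+1$, consider the vertices of $A_{M+1}$ outside the span of $\{x_j:j\le M+1,\ j\ne i\}$. These $M+1$ sets are disjoint, because any two of the spans have union $A_{M+1}$. By exchangeability, the path from $x_{M+2}$ to $A_{M+1}$ ends in $A_{M+1}\setminus A_M$ with probability at most $1/(M+1)$.

Let $X,Y$ be independent walks started from $\pi$ and killed on hitting $A_M$. By Wilson's algorithm, that probability equals $\mathbb P(\mathrm{LE}(X)\cap Y\ne\emptyset)$. So (I2) gives
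$$\mathbb P(X\cap Y\ne\emptyset)\le2^8/M.\tag{4}$$

Now condition on $A_M=A$, where $\theta(A)^t\ge1/2$. Let $\varphi\ge0$ be a top eigenfunction of $P_{V\setminus A}$ with norm one in $L^2(\pi)$. Pointwise, $\varphi/2\le P^t\varphi\le Np_t\langle\varphi,1\rangle_\pi$. Since $1\le\|\varphi\|_\infty\langle\varphi,1\rangle_\pi$, (2) gives $\langle\varphi,1\rangle_\pi^2\ge t^2/(4Q)$.

For the intersection count $J$ of the killed walks,
$$\mathbb EJ=\frac1N\Big\|\sum_{i<t}P_{V\setminus A}^i1\Big\|_{L^2(\pi)}^2\ge\frac{(t/2)^2}{N}\langle\varphi,1\rangle_\pi^2\ge\frac{t^4}{16NQ}.$$
By Lemma 1(i) and (2), the walks meet with conditional probability at least $(t/T)^4/128$. Compare with (4). ∎

**Proposition 5.** For $N\ge3$ and all $M\geq1$,
$$\mathbb P\Big(\max_{x\in V}d_{\mathcal T}(x,A_M)>CM^{-1/24}L\Big)\le CM^{-1/2}+Ne^{-N}.$$

*Proof.* Let $j$ exceed a large absolute constant, with $2^j\le N^2$. Put $t_j=\lceil T2^{-j/8}\rceil$ and $s_j=2jt_j$. Since $2^{j/8}\le N^{1/4}\le T$, we have $s_j\le4j2^{-j/8}T\le T$. By Lemma 4, the event $\mathcal G_j=\{\theta(A_{2^j})^{t_j}<1/2\}$ fails with probability at most $C2^{-j/2}$.

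Fix $i>2^j$. Given $A_{2^j}$, the path from $x_i$ to $A_{2^j}$ is distributed as the loop-erasure of a walk started from $\pi$ and stopped on that set. On $\mathcal G_j$, the walk takes more than $s_j$ steps with probability at most $4^{-j}$. Proposition 3 with $q=48$ therefore gives
$$\mathbb P\big(\mathcal G_j,\ d_{\mathcal T}(x_i,A_{2^j})>2^{-j/24}L\big)\le4^{-j}+\big(Cj^{2/3}2^{-j/12}2^{j/24}\big)^{48}\le Cj^{32}4^{-j}.$$

Sum over $2^j<i\le2^{j+1}$. Except with probability $C2^{-j/2}$, all of $A_{2^{j+1}}$ lies within distance $2^{-j/24}L$ of $A_{2^j}$. Then sum over $j\ge\lfloor\log_2M\rfloor$ with $2^j\le N^2$. The first $N^2$ samples cover $V$ except with probability $Ne^{-N}$. Small $M$ are absorbed in $C$. ∎

## 5. Blocks and the length scale

Assume (S1) and (S2) in Sections 5 and 6. Put $t_0=\min(1/\lambda_1,\,T/B^4)$. Then
$$t_0B^3/T=\min\big(B^3/(\lambda_1T),\,1/B\big)\le(\lambda_1T)^{-1/4}\to0.$$
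By (S2), eigenvalues below $1/t_0$ contribute $o(Q)$ to $Q$. In particular $t_0\ge1$ eventually. By (1),
$$t/t_0\to\infty\quad\Longrightarrow\quad t^2\varepsilon_t=o(Q)\ \text{ and }\ NB_t\ge(1-o(1))Q.\tag{5}$$

Let $X,Y$ be independent stationary walks, each killed with probability $1/T$ per step. Both survive $\lfloor T\rfloor$ steps with probability at least $c$. So Lemma 1(i), (2) and (I2) give
$$\mathbb P(\mathrm{LE}(X)\cap Y\ne\emptyset)\ge c.\tag{6}$$
By Proposition 3 and a union bound, this probability is at most $CLT/N$. Hence
$$L\ge cN/T=cT/B.\tag{7}$$

### Blocks

Fix positive integers $w,r$ with $3w<r\le T$. A *block* is a segment $X[s,s+r]$. Its *core* is $X[s+w,s+r]$. Its *margins* are $X[s,s+2w]$ and $X[s+r-w,s+r]$.

Let $Y_i=X_{s+r-i}$ be the reversed block. Define $S^Y,H^Y,W^Y$ from $Y$ as in Section 3, with a one-vertex initial path, and put
$$\Gamma=\mathrm{BE}(\text{core}),\qquad e=W^Y(0,w)+W^Y(r-2w,r).$$
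By reversibility and Proposition 3,
$$\mathbb E|\Gamma|=h(r-w),\qquad\big\||\Gamma|\big\|_2\le CKr^{2/3},\qquad\mathbb Ee\le CKw^{2/3}.\tag{8}$$
A *loop of duration $u$* is a coincidence $X_i=X_{i+u}$.

**Lemma 6.** Suppose a block has no loop of duration at least $w$, and let $s\le\sigma<s+w$. Let $\gamma$ be an initial segment of $\mathrm{BE}(X[\sigma,s+r])$ ending at a vertex that the block visits only after time $s+r-w$. Then the vertex sets of $\gamma$ and $\Gamma$ differ only within the margins, and $\big||\gamma|-|\Gamma|\big|\le e$.

We call such a path $\gamma$ *standard*.

*Proof.* Put $i=s+r-\sigma\in(r-w,r]$. The paths $\mathrm{BE}(X[\sigma,s+r])$ and $\Gamma$ are the reversals of $S_i^Y$ and $S_{r-w}^Y$.

These two erasures agree up to the vertex at height $H_*=\min_{[r-w,i]}H^Y$. That vertex is visited by $Y$ during $[r-w,i]$. So its last visit $v$ up to time $r-w$ satisfies $v>r-2w$, and $H^Y_v=H_*$. The remaining parts of both erasures therefore lie in $Y[r-2w,r]$, and both have length at most $W^Y(r-2w,r)$.

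Passing to $\gamma$ removes from $S_i^Y$ an initial segment equal to $S^Y_{v'}$ for some $v'<w$. This segment lies in $Y[0,w]$ and has length at most $W^Y(0,w)$. ∎

### Blockwise erasure

Cut a walk into consecutive blocks. On reading $X[s,s+r]$, replace the current simple path $\eta$ by
$$\eta^a\oplus\mathrm{BE}(X[\sigma,s+r]),$$
with $a,\sigma$ as in Lemma 2. Call the appended path the *piece* of the block. Later blocks may shorten or delete it. By Lemma 2 and induction, the current path has the law of the ordinary loop-erasure.

Suppose the walk has no loop of duration in $[w,2r]$. If $a$ lies in the preceding block, then all visits to $a$ in the two blocks occur during $(s-w,s+w)$. So the new piece is standard, and the preceding piece remains standard if it was so before. The first piece of a walk is also standard.

**Lemma 7.** For large $n$ there is $t_*\le T$ with $h(t_*)\ge cL$.

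*Proof.* Let $t=t_*$ attain the maximum defining $K$. It suffices to show that $\liminf t/T>0$. Suppose instead that $t=o(T)$ along a subsequence.

Since $Kt^{2/3}=h(t)\le t$, (7) gives $t\ge K^3\ge cT/B^3$. Thus $t/t_0\to\infty$.

Fix $\delta\in(0,1/4)$, and put $r=t$, $w=\lceil\delta t\rceil$ and $u=\lfloor w/3\rfloor$. Cover $[0,2t]$ by $O(1/\delta)$ intervals of $u$ integers. A loop of duration at least $w$ joins two intervals at distance at least $u$. By Lemma 1(ii) and (5), such a loop occurs with probability at most $C\delta^{-2}u^2(1+\varepsilon_u)/Q=o(1)$.

If there is no such loop, the blockwise erasure of $X[0,2t]$ consists of two standard pieces. Lemma 6, (8) and Cauchy–Schwarz give
$$h(2t)\ge2h(t-w)-CKw^{2/3}-o(Kt^{2/3}).$$
Proposition 3 gives $h(t-w)\ge h(t)-CKw^{2/3}$. Also $h(t)=Kt^{2/3}$ and $h(2t)\le K(2t)^{2/3}$. Hence $2^{2/3}\ge2-C\delta^{2/3}$, which is false for small $\delta$. ∎

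## 6. Coupling with the complete graph

Put
$$\alpha=1/(\lambda_1T)\to0,\qquad w=\lceil\alpha^{1/2}T\rceil,\qquad r=\lceil\alpha^{1/8}T\rceil,\qquad u=\lfloor w/3\rfloor.$$
Since $\lambda_1u\ge c\alpha^{-1/2}$, (1) gives $\varepsilon_u=o(\alpha)$ and $NB_u\ge Q/2$. So both bounds of Lemma 1(ii), with $t=u$, are at most
$$C|I||I'|/T^2.\tag{9}$$

For two independent stationary blocks, let $\chi$ be the probability that $\Gamma$ of the first meets the core of the second. Define
$$m=\lceil1/\chi\rceil,\qquad\bar h=h(r-w),\qquad\ell=\bar h\sqrt m.$$
By (9), $\chi\le C(r/T)^2$, so $\sqrt m\ge cT/r\to\infty$.

Given lifetimes $\zeta_1,\dots,\zeta_k$, build a forest $F$ in $G$ by Wilson's procedure. The $i$th walk starts at $x_i$ and runs until it hits the existing forest or reaches time $\zeta_i$. Its loop-erasure is then added. If it has not hit the forest, its endpoint becomes a root.

Build $\tilde F$ in $K_m$ in the same way, with lifetimes $\lfloor\zeta_i/r\rfloor$ and walks whose positions are i.i.d. uniform. Call their starting points $y_i$.

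**Proposition 8.** Fix $k$, $C_0$ and $\delta>0$. There is a coupling in which the walks on $K_m$ are independent of $(x_1,\dots,x_k)$ and the following hold with probability $1-o(1)$, uniformly over $\zeta_i\le C_0T$.

- The vertices $x_i,x_j$ are connected in $F$ if and only if $y_i,y_j$ are connected in $\tilde F$.
- In that case $|d_F(x_i,x_j)-\bar h\,d_{\tilde F}(y_i,y_j)|\le\delta L$.
- The same estimate holds for the distances from $x_1$ and $y_1$ to their roots.

*Proof.* Generate $\lfloor\zeta_i/r\rfloor+1$ full blocks of the $i$th walk, whether or not they are used. Number all blocks $1,\dots,\nu$ in order, so that $\nu=O(T/r)$. Two blocks are *adjacent* if they are consecutive in the same walk.

**Step 1: independent cores.** Given everything up to the start of a block, the first vertex of its core is within total variation distance $\varepsilon_w$ of $\pi$. So, except with probability $\nu\varepsilon_w=o(1)$, the cores agree with i.i.d. stationary segments that are independent of the $x_i$.

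For these independent cores put $I_{bb'}=1\{\Gamma_b\cap\text{core}_{b'}\ne\emptyset\}$, for $b<b'$. The probability that one core meets two specified others is $O(r^4/T^4)$. To see this, stop the first core on hitting one of them, apply (9) to its remainder and the other one, and sum over the two orders.

Let $\xi_1,\dots,\xi_\nu$ be i.i.d. uniform vertices of $K_m$. Apply (I5) to $(I_{bb'})$ and to $(1\{\xi_b=\xi_{b'}\})$, noting that $|\chi-1/m|\le\chi^2$. The arrays can be coupled, independently of the $x_i$, so that except with probability $O(r/T)$,
$$I_{bb'}=1\{\xi_b=\xi_{b'}\}\quad\text{for all }b<b'.$$
Use the $\xi_b$ as the positions of the walks on $K_m$.

**Step 2: a good event.** With probability $1-o(1)$ the following also hold.

- (E1) No walk has a loop of duration in $[w,2r]$.
- (E2) No margin of a block meets another, non-adjacent block.
- (E3) No block meets two other blocks that are non-adjacent to it.
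- (E4) The last block of each walk meets no non-adjacent block, and adjacent blocks have different labels $\xi_b$.

For (E1), apply (9) to $O(Tr/u^2)$ pairs of intervals of $u$ integers. The failure probability is $O(r/T)$. For (E2) it is $O(\nu^2rw/T^2)=O(w/r)$. Given (E2), non-adjacent blocks can meet only in their cores, so (E3) costs a further $O(\nu^3r^4/T^4)=O(r/T)$. Finally (E4) fails with probability $O(\nu r^2/T^2)=O(r/T)$.

Call a block *irregular* if it is first or last in its walk, or if it meets a non-adjacent block. By (9), the number $\nu'$ of irregular blocks has bounded expectation.

**Step 3: the two constructions agree.** Build $F$ by blockwise erasure, but use ordinary erasure for the partial block in which a walk stops. By Lemma 2, with $A$ the existing forest, $F$ has the correct law. Assign each vertex to the block that added it, and assign $x_i$ to the first block of its walk.

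Process block $b$ and position $\xi_b$ in parallel. Say that two non-adjacent blocks *collide* when the later one hits the surviving piece of the earlier one. On the good event we claim that, after each step:

- the current graph in $K_m$ is obtained from the one in $G$ by contracting, for each label $\xi$, the connected set of surviving vertices whose blocks have label $\xi$;
- every surviving piece is standard, unless its block has collided or is last in its walk.

A last block may add no vertex. This affects only a root and changes distances in $K_m$ by at most one.

Consider the next block $b'$, and a surviving block $b$ that is not adjacent to it. If the blocks are disjoint, then $I_{bb'}=0$ and there is no collision. If they meet, then by (E3) and (E4) neither is a last block and $b$ has not collided before. So the piece of $b$ is standard. By Lemma 6 and (E2), $b'$ hits it exactly when $I_{bb'}=1$.

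Thus $b'$ collides with $b$ if and only if $\xi_b=\xi_{b'}$. By (E3) there is at most one such $b$. There are three cases.

1. There is no such $b$. Then $b'$ attaches to the preceding piece, or starts a new path. Its piece is standard unless it is a last block. In $K_m$ a new vertex is appended.
2. The block $b$ lies on the current path. The pieces between $b$ and $b'$ are erased, and $b'$ attaches to the piece of $b$. In $K_m$ the corresponding loop is erased.
3. The block $b$ lies in the existing forest. Both walks stop and attach there.

In cases 1 and 3 the preceding piece, if standard, remains so by (E1). This proves the claim, and with it the statement about connections.

**Step 4: lengths.** Each path of $F$ in the statement traverses the whole piece of every regular block on the corresponding path of $\tilde F$. Apart from these, it uses only pieces of irregular blocks. The regular blocks on it form at most $\nu'$ runs of consecutive indices. By Lemma 6, the error in the statement is at most
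$$\sum_be_b+2\nu'\max_{j\le\nu}\Big|\sum_{b\le j}(|\Gamma_b|-\bar h)\Big|+(\nu'+1)\Big(\bar h+\max_b|\text{piece}_b|\Big).$$

By (8), the first sum has mean $O(\nu Kw^{2/3})=O(\alpha^{1/3-1/8}L)=o(L)$. Also $\bar h\le Kr^{2/3}=o(L)$.

Both maxima have second moment $O(\nu K^2r^{4/3})=O(L^2(r/T)^{1/3})=o(L^2)$. For the first, apply Doob's inequality to the independent cores. For the second, Lemma 2 shows that the length of a newly added piece is conditionally dominated in law by $W(0,r)$ for the current path, and Proposition 3 applies.

Since $\nu'$ is tight, the total error is $o(L)$ in probability. ∎

### Proof of Theorem B(i)

**The scales.** Apply Proposition 8 with $k=1$ and $\zeta_1=t_*$. It gives $H_{t_*}\le\bar hT/r+o(L)$ with probability tending to one. Since $\|H_{t_*}\|_2\le CL$, Lemma 7 yields $\bar hT/r\ge cL$. Hence
$$\ell\ge cL.\tag{10}$$

Now kill the walks on $G$ with probability $1/(\beta T)$ per step, where $\beta\ge1$ is fixed. The ratios $\zeta_i/T$ are tight, so Proposition 8 still applies. The walks on $K_m$ are then killed with probability
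$$\kappa=1-(1-1/(\beta T))^r\le r/(\beta T)$$
per step.

Take $\beta=1$ and $k=2$. By (6), $x_1$ and $x_2$ are connected with probability at least $c$. By a union bound, $y_1$ and $y_2$ are connected with probability at most $(1+T/r)^2/m$. Therefore $\sqrt m\le CT/r$. Since $m$ does not depend on $\beta$, we have $\kappa\sqrt m\le C/\beta$ for every $\beta$.

**The mean-field property.** The full killed forest on $K_m$ gives a forest with component sizes $n_1,\dots,n_j$ probability proportional to $(m\kappa/(1-\kappa))^j\prod_in_i$. Such a forest lies in exactly $m^{j-2}\prod_in_i$ spanning trees. So the killed forest is a uniform spanning tree with each edge deleted independently with probability $\kappa$.

By (I3), the $y_i$ are all connected except with probability $C_k/\beta$. By Proposition 8, the same holds for the $x_i$, up to $o(1)$. When they are connected, (I1) identifies their distances in $F$ with their distances in $\mathcal T$.

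The walks on $K_m$ are independent of the $x_i$. So Proposition 8, (10) and (I3) give, for bounded Lipschitz $f$,
$$\limsup_n\ \mathbb E\Big|\mathbb E\big[f\big((d_{\mathcal T}(x_i,x_j)/\ell)_{i,j}\big)\mid x_1,\dots,x_k\big]-\mu_k(f)\Big|\le C_{k,f}/\beta.$$
Letting $\beta\to\infty$ shows that $(G_n)$ is mean-field.

**GHP convergence.** Fix $\varepsilon,\delta>0$. By Proposition 5 and (10), there is $M$ such that, for large $n$, every vertex is within $\varepsilon\ell$ of $A_M$ with probability at least $1-\delta$.

Let $M'>M$, and write $d_{ij}$ for the distances between samples. The point at distance $s$ from $x_i$ on the path to $x_j$ has distance $\max(d_{il}-s,\ d_{jl}-d_{ij}+s)$ from $x_l$. So the largest distance from a point of $A_M$, viewed as a real tree, to $\{x_1,\dots,x_{M'}\}$ is a continuous function of the distance matrix. In the CRT it tends to zero as $M'\to\infty$.

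Hence, for some $M'$ and all large $n$, the samples $x_1,\dots,x_{M'}$ are $2\varepsilon\ell$-dense in $\mathcal T$ with probability at least $1-2\delta$.

If some ball of radius $2\varepsilon\ell$ has mass below $1/(2M')$, then given $\mathcal T$ it contains no sample with probability at least $1/2$. Such a ball therefore exists with probability at most $4\delta$. Now (I6) applies. ∎

## 7. Proof of Theorem B(ii)

Suppose $(G_n)$ is mean-field but $\lambda_1T\le C_0$ along a subsequence. Let $\varphi$ be a $\lambda_1$-eigenfunction with norm one in $L^2(\pi)$. It has mean zero. By transitivity, $\|\varphi\|_\infty^2$ is at most the multiplicity of $\lambda_1$, which is at most $\lambda_1^2Q\le C_0^2$.

For a stationary walk, apply Doob's inequality to the martingale $(1-\lambda_1)^{-s}\varphi(X_s)$. For small $\delta$ and large $n$ this gives
$$\mathbb E\max_{s\le\delta T}(\varphi(X_s)-\varphi(X_0))^2\le C\delta.$$
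Lemma 4 with $t=\lceil\delta^2T\rceil$ gives $\mathbb P(\tau_{A_M}>\delta T)\le C\delta^{-8}/M+2^{-1/(2\delta)}$.

Let $\hat x$ be the vertex of $A_M$ nearest to $x$ in $\mathcal T$. By Wilson's algorithm, choosing $\delta$ small and then $M$ large, we get for large $n$
$$\mathbb E(\varphi(x_i)-\varphi(\hat x_i))^2\le1/100\qquad(i>M).\tag{11}$$

Partition $\{M+1,\dots,M'\}$ according to the value of $\hat x_i$. Choose $\iota$ uniformly from the class of $M+1$. By exchangeability, (11) also holds with $i=\iota$. Since $\hat x_\iota=\hat x_{M+1}$,
$$\mathbb E(\varphi(x_{M+1})-\varphi(x_\iota))^2\le4/100.\tag{12}$$

In the CRT, the subtree hanging off $A_M$ that contains $x_{M+1}$ has positive mass almost surely. So we can fix $M'$ with $\mathbb P_{\rm CRT}(\iota\ne M+1)\ge1/2$.

The partition is determined by the combinatorial shape of the tree spanned by the $M'$ samples. Among tree metrics, this shape is locally constant at any binary tree with positive edge lengths. So the mean-field property gives
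$$\mathbb P(\iota=j\mid x_1,\dots,x_{M'})\to\mathbb P_{\rm CRT}(\iota=j)\quad\text{in probability.}$$
Since $\varphi$ is uniformly bounded, the left side of (12) tends to $2\,\mathbb P_{\rm CRT}(\iota\ne M+1)\ge1$. This contradicts (12). ∎

## 8. Proof of Theorem A

Let the degree $\Delta$ be bounded. Constants may now depend on this bound. By Theorem B, it suffices to show that (a) implies (S1) and (S2), and that (b) implies (a).

We use a theorem of Tessera and Tointon [TT, Proposition 6.1]. If a vertex-transitive graph has $v(R)\ge R^q$ with $q\geq1$, and $k=\lfloor q\rfloor$, then
$$v(r)\ge c_k\min(r^{k+1},R^{q-k}r^k)\qquad(1\le r\le R).$$
Take $R=D$ and $q=\min(4,\log N/\log D)$. In each of the cases $q=4$, $3\le q<4$ and $q<3$, this yields
$$v(r)\ge c\min\big(r^4,\ N(r/D)^3\big)\qquad(1\le r\le D).\tag{13}$$

Put $Q'=N\sum_{r=1}^Dr^3/v(r)$, so that $Q'\ge cN$. Let $\mathcal N(x)=\#\{j\ge1:\lambda_j\le x\}$.

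**Upper bound on $\mathcal N$.** We use the spectral embedding of Lyons and Oveis Gharan [LO]. Let $x\ge\lambda_1$, and let $\Pi$ be the projection in $\ell^2(V)$ onto the eigenvalues in $(0,x]$. By transitivity its diagonal entries all equal $\mu=\mathcal N(x)/N$. For each $y$,
$$\sum_zP(y,z)\|\Pi\delta_y-\Pi\delta_z\|^2=2((I-P)\Pi)(y,y)\le2x\mu.$$
So $\|\Pi\delta_y-\Pi\delta_z\|^2\le4\Delta x\mu$ for neighbours $y,z$.

By the triangle inequality, $\Pi(o,z)\ge\mu/2$ on the ball of radius $\rho=(4\Delta x)^{-1/2}$ about $o$. Since $\sum_z\Pi(o,z)=0$ and $\sum_z\Pi(o,z)^2=\mu$, we get
$$\rho<D,\qquad\mathcal N(x)\le4N/v(\rho).\tag{14}$$
In particular $\lambda_1\ge c/D^2$. Summing $\mathcal N(x)/x^2$ over $x=4^i\lambda_1$ gives $Q\le CQ'$.

**Lower bound on $Q$.** Put $f(r)=r^4/v(r)$, and let $r$ range over the powers of $8$ in $[1,D]$. Then $Q'\le CN\sum_rf(r)$.

Call $r$ *doubling* if $v(8r)\le2\cdot8^4v(r)$. Otherwise $f(8r)\le f(r)/2$. Hence
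$$\sum_rf(r)\le2f(1)+2\sum_{r\text{ doubling}}f(8r).$$

For doubling $r$, choose at least $N/v(8r)$ vertices $z$ at mutual distances greater than $8r$. The functions $(2r-d_G(z,\cdot))_+$ have disjoint, non-adjacent supports. Their Rayleigh quotients are at most $v(2r)/(r^2v(r))\le C/r^2$. By the min–max principle, $N/v(8r)\le1+\mathcal N(C/r^2)$. Therefore
$$Q'\le CN+C\sum_rr^4\big(1+\mathcal N(C/r^2)\big)\le C(Q+D^4).\tag{15}$$

**(a) implies (S1) and (S2).** By (a) and (15), $D^4=o(Q)$. Together with $\lambda_1\ge c/D^2$, this gives (S1).

By (13) and (14), $\mathcal N(x)\le C(Nx^2+D^3x^{3/2})$. Sum $\mathcal N(x)/x^2$ over the dyadic scales between $c/D^2$ and $B^4/T$. Since $D^2\le T$ eventually,
$$\sum_{j\ge1:\ \lambda_j\le B^4/T}\lambda_j^{-2}\le CN\log(2+B)+CD^4.$$
Along subsequences with $B\to\infty$, this is $o(Q)$. Along subsequences with $B$ bounded, the sum is eventually empty by (S1). This proves (S2).

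**(b) implies (a).** Suppose $D^4\ge cQ'$ along a subsequence. Then $D^4\ge cN$, so (13) gives $v(D/3)\ge cN$.

Consider the balls of radius $D/3$ about $o$ and about a vertex at distance $D$ from $o$. They show that $d_G(o,\cdot)$ has variance at least $cD^2$ under $\pi$. Its Dirichlet energy is at most $1$, so $\lambda_1\le C/D^2$. Then $\lambda_1^2Q\le CQ'/D^4\le C$, contradicting (b). ∎
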